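\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CP}{{\mathbf C}{\rm P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Diff}{Diff}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}
\title{The existence of critical three-forms in six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
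\maketitle

\begin{abstract}
\noindent We prove that every closed simply connected spin $6$-manifold $M$ with $b_3(M)\ge 6$ has a complex structure whose canonical bundle is holomorphically trivial and which satisfies the $\partial\bar\partial$-lemma. No condition is placed on the cup product, the Pontryagin class or the torsion. It follows that every non-zero class in $H^3(M,\R)$ contains a nondegenerate critical point of Hitchin's volume functional. Since the spin condition and $b_3>0$ are necessary, this settles the existence problem for simply connected manifolds except when $b_3=2$ or $4$.
\end{abstract}

\section{Introduction}

In \cite{Hi} Hitchin attached a volume
$$\Phi(\Omega)=\int_M\sqrt{|\lambda(\Omega)|}$$
to a $3$-form on a closed oriented $6$-manifold, using a quartic invariant $\lambda$, and proposed to treat it as a nonlinear substitute for the norm in Hodge theory. The critical points of $\Phi$ in a de Rham class which have $\lambda(\Omega)<0$ everywhere are exactly the real parts of nowhere vanishing holomorphic $3$-forms for complex structures on $M$. When the $\partial\bar\partial$-lemma holds they are nondegenerate modulo diffeomorphisms, and so persist in nearby classes.

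What this theory lacks is a counterpart of the Hodge theorem itself: a statement that critical points exist. Two conditions are necessary. The manifold must be spin and the class must be non-zero. We show that for simply connected manifolds with $b_3\ge 6$ there are no others. The main result, Theorem \ref{main}, is that {\it every closed simply connected spin $6$-manifold with $b_3\ge 6$ is diffeomorphic to a complex threefold with trivial canonical bundle which satisfies the $\partial\bar\partial$-lemma}. From this we deduce in Theorem \ref{hodge} that {\it every non-zero cohomology class on such a manifold contains a nondegenerate critical point of $\Phi$}. The number $b_3$ is even and the value $0$ is excluded, so only $b_3=2$ and $4$ remain. Our method does not reach these two cases.

The examples previously known form particular families. Outside K\"ahler geometry, the conifold transitions of Clemens and Friedman \cite{Fr86},\cite{Fr91} give the connected sums of $k\ge2$ copies of $S^3\times S^3$ \cite{LT}. Flops give infinitely many cubic forms with $b_2=1$ \cite{Fr91},\cite{OV}. Fine and Panov \cite{FP} and Hashimoto and Sano \cite{HS} obtained examples with arbitrarily large $b_2$. Here the diffeomorphism type is prescribed in advance. In particular, for the manifolds considered, we solve Yau's problem \cite{Yau} on the existence of complex structures, and do so with trivial canonical bundle. The complex structures recently found on $S^6$ by Alp\"oge and Claude (see \cite{En}), and on $S^2\times S^4$ \cite{GFL}, have $b_3=0$, so their canonical bundles are not trivial.

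The proof constructs one threefold with $b_3=4$ and a large supply of disjoint rational curves. We flop some of these to correct the cubic form and the Pontryagin class, and apply a conifold transition to the others to cut down the second homology. The threefold is a smoothing of two rational threefolds glued along a K3 surface. The idea that a non-projective gluing of this kind allows $b_2$ to be unbounded is due to Hashimoto and Sano. Our K3 surface is a family of plane cubics, and the rational curves which do most of the work are lines through three of its sections. Collinearity then encodes a presentation of the required homology group. By changing the embedding of the cubics we make the number of such lines tend to infinity, while the error which they have to correct stays fixed.

Section 2 contains the topology and the two operations on rational curves. In Section 3 we find a suitable presentation of a finitely generated abelian group. Section 4 introduces the K3 surface and the curves, and Section 5 constructs the threefold with $b_3=4$. The two theorems are proved in Section 6.

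\section{Six-manifolds}

\subsection{Invariants}

From now on a {\it six-manifold} is smooth, closed, oriented, simply connected and spin. Diffeomorphisms preserve orientation, and homology has integer coefficients unless stated otherwise. If $H_2$ of a six-manifold is free then so is all of its homology.

\begin{definition}
Let $L$ be a free abelian group of finite rank. Define $\cW(L)$ to be the group of pairs $(\mu,p)$, where $\mu$ is an integer-valued symmetric trilinear form on $L^*$ and $p\in L$, such that
$$4\mu(\xi,\xi,\xi)\equiv \xi(p) \pmod{24}\qquad\mbox{for all }\xi\in L^*.$$
For $v\in L$ put $\delta(v)=(v\otimes v\otimes v,\,4v)\in\cW(L)$.
\end{definition}

A homomorphism $x:L\to L'$ induces $x_*:\cW(L)\to\cW(L')$, and $x_*\delta(v)=\delta(xv)$.

If $X$ is a six-manifold with $H_2(X)$ free, the cup product and the Poincar\'e dual of $p_1(X)$ define an element $w(X)\in\cW(H_2(X))$. We use Wall's classification in the following form (\cite{Wall}, Theorem 5 and its proof; see also \cite{Zh}): {\it if $X,X'$ have free homology and the same $b_3$, then any isomorphism $H_2(X)\to H_2(X')$ taking $w(X)$ to $w(X')$ is induced by a diffeomorphism.}

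Fix a basis $v_1,v_2,\dots$ of $L$, and let $\Sigma\subset L$ be the finite set of non-zero vectors $\sum a_iv_i$ with $\sum|a_i|\le3$.

\begin{prp}\label{gen}
Every element of $\cW(L)$ is a linear combination of the $\delta(\sigma)$, $\sigma\in\Sigma$, with non-negative integer coefficients.
\end{prp}
\begin{prf}
Since $\delta(-\sigma)=-\delta(\sigma)$, it is enough to show that these elements generate the group. Let $\mu_{ijk}$ be the components of $\mu$. Subtracting multiples of $\delta(v_i+v_j+v_k)$, we make $\mu_{ijk}=0$ for distinct $i,j,k$.

The congruence, applied to a sum of two dual basis vectors, gives $\mu_{iij}\equiv\mu_{ijj}$ mod $2$. For $\delta(v_i\pm v_j)$ this pair of components is $(\pm1,1)$, so we can make both vanish. We remove $\mu_{iii}$ with $\delta(v_i)$. Now $\mu=0$ and so $p\in24L$. Finally, $8\delta(v_i)-\delta(2v_i)=(0,24v_i)$.
\end{prf}

\subsection{Surgery}

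Let $c=(c_1,\dots,c_n)$ be classes in $H_2(X)=\pi_2(X)$. By general position they are represented by disjoint embedded $2$-spheres, uniquely up to isotopy. The normal bundles are trivial because $X$ is spin, and the oriented framings are unique up to homotopy because $\pi_2(SO(4))=0$. Replacing each $S^2\times D^4$ by $D^3\times S^3$ thus gives a well-defined manifold, which we denote by $X/c$.

\begin{prp}\label{surg}
Let $K\subset H_2(X)$ be the subgroup generated by $c_1,\dots,c_n$.
\begin{enumerate}
\item $X/c$ is a six-manifold with
$$H_2(X/c)=H_2(X)/K,\qquad b_3(X/c)=b_3(X)+2(n-\rk K).$$
\item If $H_2(X)$ and $H_2(X)/K$ are free, then $w(X/c)$ is the image of $w(X)$.
\item If $K$ is free, the diffeomorphism type of $X/c$ depends only on $K$ and $n$.
\end{enumerate}
\end{prp}
\begin{prf}
The trace of the surgery is obtained from $X$ by attaching $3$-handles and from $X/c$ by attaching $4$-handles. So it and $X/c$ are simply connected and spin, and both have second homology $H_2(X)/K$. The Euler characteristic drops by $2n$ from $X$ to $X/c$, which gives $b_3$. Part (ii) is the cobordism invariance of the numbers $\xi^3$ and $p_1\xi$.

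The surgeries can be performed one at a time in any order. Each depends only on the class of the sphere, up to sign and modulo the classes already used. Hence $X/c$ is unchanged when $GL(n,\Z)$ acts on $c$. This group acts transitively on the generating $n$-tuples of a free abelian group, which proves (iii).
\end{prf}

The next result reduces the treatment of torsion to Wall's theorem.

\begin{prp}\label{tors}
Every six-manifold $M$ is diffeomorphic to $M'/g$, where $H_2(M')$ is free, the classes $g=(g_1,\dots,g_s)$ are linearly independent, and $b_3(M')=b_3(M)$.
\end{prp}
\begin{prf}
The Hurewicz map onto $H_3(M)$ is surjective, and torsion classes have zero intersection numbers. By the Whitney trick we can therefore represent generators of the torsion of $H_3(M)$ by $s$ disjoint embedded $3$-spheres. Their complement $M^\circ$ is simply connected and there is an exact sequence
$$0\to\Z^s\to H_2(M^\circ)\to H_2(M)\to0,$$
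in which $\Z^s$ is generated by the meridian $2$-spheres.

It follows that $\Ext(H_2(M),\Z)\to\Ext(H_2(M^\circ),\Z)$ is surjective. This map is restriction to $M^\circ$ on the torsion of $H^3(M)$. It is zero, since that torsion is generated by the Poincar\'e duals of the spheres. So $H_2(M^\circ)$ is free.

The $3$-spheres have trivial normal bundles since $\pi_2(SO(3))=0$. Let $M'$ be the result of surgery on them. Up to homotopy it is obtained from $M^\circ$ by attaching cells of dimensions $4$ and $6$, so it is a six-manifold with $H_2(M')=H_2(M^\circ)$. Surgery on the meridians recovers $M$, and Proposition \ref{surg} gives the equality of Betti numbers.
\end{prf}

\subsection{Flops and conifold transitions}

\begin{definition}
A $\partial\bar\partial$-Calabi-Yau threefold is a compact simply connected complex threefold $X$ with trivial canonical bundle and $H^2(X,\cO)=0$ which satisfies the $\partial\bar\partial$-lemma. A $(-1,-1)$-curve is a smooth rational curve with normal bundle $\cO(-1)\oplus\cO(-1)$.
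\end{definition}

By the Hodge decomposition, such a threefold has $H^i(X,\cO)=H^0(X,\Omega^i)=0$ for $i=1,2$.

Suppose that a smooth curve $C$ with normal bundle $N_C$ is blown up in a compact complex threefold, with exceptional divisor $E$. If $D$ is a class in $H^2$ of the original threefold and $\tilde D=D-aE$, the standard formulae for the blow-up give
\begin{equation}\label{blow}
\begin{split}
\tilde D^3&=D^3-3a^2\,D\cdot C+a^3\deg N_C,\\
p_1\cdot\tilde D&=p_1\cdot D-3\,D\cdot C+a\deg N_C.
\end{split}
\end{equation}

The {\it flop} $X^+$ of a $(-1,-1)$-curve $R\subset X$ is obtained by blowing up $R$ and contracting the exceptional quadric along its other ruling. The complement of $R$ is unchanged, and this identifies the fundamental groups and the second homology groups of $X$ and $X^+$.

If $X$ is $\partial\bar\partial$-Calabi-Yau then so is $X^+$. Indeed the holomorphic volume form extends, $H^2(\cO)$ is a bimeromorphic invariant, and the $\partial\bar\partial$-lemma is preserved by blowing up a curve \cite{RYY} and by blowing down (\cite{DGMS}, 5.22). The class on $X^+$ corresponding to $D$ pulls back to $D+(D\cdot R)E$, and has degree $-D\cdot R$ on the new curve. Applying (\ref{blow}) on both sides we find
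\begin{equation}\label{flop}
w(X^+)=w(X)-\delta([R]).
\end{equation}

The second operation is provided by the following known theorem.

\begin{thm}\label{coni}
Let $R_1,\dots,R_n$ be disjoint $(-1,-1)$-curves in a $\partial\bar\partial$-Calabi-Yau threefold $X$. Suppose that their classes $c=(c_1,\dots,c_n)$ satisfy a relation in $H_2(X,\Q)$ in which every coefficient is non-zero. Then the space obtained by contracting the curves can be smoothed, and a general small smoothing is a $\partial\bar\partial$-Calabi-Yau threefold diffeomorphic to $X/c$.
\end{thm}

The existence of the smoothing is due to Friedman \cite{Fr86}, Tian, Kawamata and Ran. Tian's version \cite{Ti} assumes the $\partial\bar\partial$-lemma and not a K\"ahler metric. The $\partial\bar\partial$-lemma for the smoothing is proved, under the hypotheses above, in \cite{Fr19}, Sections 2 and 3. For the description by surgery see \cite{Fr91}, Section 8.

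\section{Linear algebra}

Fix now a six-manifold $M$ with $b_3(M)\ge6$, and take $M'$ and $g$ from Proposition \ref{tors}. Put
$$L=H_2(M'),\qquad G=H_2(M)=L/\langle g_1,\dots,g_s\rangle,$$
let $\rho:L\to G$ be the projection, and let $\Sigma\subset L$ be as in Proposition \ref{gen}.

We want to present $G$ by relations of the kind which a line through three points imposes. To apply Theorem \ref{coni} there must be a dependence which involves all the relations. To keep $b_3$ small there must be only one.

For a finite set $B$, let $\Lambda_B$ be the free abelian group on generators $\ell$ and $y_b$, $b\in B$. A {\it triple} is a subset $\theta\subset B$ with three elements, and we write
$$y(\theta)=\ell-\sum_{b\in\theta}y_b.$$

\begin{prp}\label{pres}
There exist a finite set $B$, vectors $x_b\in L$ and positive integers $n_b$ for $b\in B$, and a list of triples $\theta_1,\dots,\theta_J$ covering $B$, such that:
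\begin{enumerate}
\item the $y(\theta_j)$ generate the kernel of the homomorphism
$$\Lambda_B\to G\oplus\Z,\qquad \ell\mapsto(0,3),\quad y_b\mapsto(\rho x_b,1);$$
\item up to scale the $y(\theta_j)$ satisfy exactly one linear relation, and it has the form $\sum\epsilon_jy(\theta_j)=0$ with every $\epsilon_j=\pm1$;
\item every $\sigma\in\Sigma$ is one of the $x_b$, there is an element $z\in B$ with $x_z=0$ and $n_z=1$, and $\sum_b n_b\,\delta(x_b)=0$.
\end{enumerate}
\end{prp}
\begin{prf}
Start with $B_0=\Sigma\sqcup\{z_1,z_2,z_3,z_4\}$, and put $x_\sigma=\sigma$ and $x_{z_i}=0$. Let $K_0$ be the kernel of the homomorphism in (i) on the span of the $y_b$, $b\in B_0$. The vector $y_{z_4}-y_{z_3}$ is primitive in $K_0$, so it is the sum of the elements of some basis of $K_0$.

Let $\kappa$ be an element of this basis. Its coefficients add up to zero, so we can write
$$\kappa=\sum_{i=1}^n(y_{a_i}-y_{b_i}),\qquad a_i,b_i\in B_0.$$
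Choose $u_0=u_n\in B_0$ different from $a_1$ and $b_n$. Adjoin $2n-1$ new elements $u_1',u_1,u_2',\dots,u_{n-1},u_n'$, and take the $2n$ triples
$$\{u_{i-1},a_i,u_i'\}\ \mbox{ with sign }-1,\qquad \{u_i',b_i,u_i\}\ \mbox{ with sign }+1.$$
The signed sum of the corresponding $y(\theta)$ is $\kappa$. Taken in order, each of the first $2n-1$ triples introduces one new element. We call these {\it defining} triples, and choose the vector $x_b$ of the new element so that the three vectors of the triple add up to zero.

Do this for each basis element, and let $B$ be the resulting set. Finally add $\{z_1,z_2,z_3\}$ with sign $-1$ and $\{z_1,z_2,z_4\}$ with sign $+1$. These contribute $y_{z_3}-y_{z_4}$, so the total signed sum is zero.

The vectors $y(\theta)$ for $\{z_1,z_2,z_3\}$ and the defining triples lie in the kernel in (i). Together with the $y_b$, $b\in B_0$, they form a basis of $\Lambda_B$, so the kernel is the direct sum of their span and $K_0$. Modulo that span, the last triple belonging to $\kappa$ gives $\kappa$. Hence the triples other than $\{z_1,z_2,z_4\}$ give a basis of the kernel. This proves (i) and (ii).

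Each $\sigma\in\Sigma$ lies in some triple because $y_\sigma+y_{-\sigma}-2y_{z_1}\in K_0$, and the other elements of $B$ do so by construction. By Proposition \ref{gen} we can write $-\sum_{b\in B}\delta(x_b)=\sum_\sigma k_\sigma\delta(\sigma)$ with $k_\sigma\ge0$. Put $n_\sigma=1+k_\sigma$, put $n_b=1$ for all other $b$, and take $z=z_1$.
\end{prf}

\section{An elliptic K3 surface}

\subsection{The surface}

For general facts about K3 surfaces we refer to \cite{Huy}.

\begin{prp}\label{k3}
For each $d\ge5$ there is a smooth quartic $S\subset\CP^3$ of Picard number $20$ and an elliptic fibration $\pi:S\to\CP^1$ with a section, all of whose fibres are reduced and irreducible, with the following property. The hyperplane class $A$ and the fibre class $F$ satisfy $A\cdot F=d$ and form a basis of a primitive sublattice of $\Pic S$.
\end{prp}
\begin{prf}
By surjectivity of the period map there is a K3 surface with Picard lattice $\Z A\oplus\Z F$, where $A^2=4$, $A\cdot F=d$, $F^2=0$ and $A$ is in the positive cone. We have $(aA+bF)^2=2a(2a+db)$. So there is no class of square $-2$, and the degree of a non-zero isotropic class is a non-zero multiple of $d$.

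It follows that $A$ is ample, and very ample by Saint-Donat's criterion \cite{SD}. It also follows that $|F|$ is a base point free pencil of reduced irreducible curves of arithmetic genus one. Both line bundles have vanishing $H^1$, so these properties persist under small deformations on which $A$ and $F$ remain of type $(1,1)$.

Such deformations correspond to small movements of the period plane $\Pi\subset\Lambda\otimes\R$, where $\Lambda$ is the orthogonal complement of $A,F$ in the K3 lattice. Choose an integral class $D_0$ with $D_0\cdot F=1$. The orthogonal projection of $D_0+\Lambda$ to $\Lambda\otimes\Q$ is a translate of $\Lambda$, so the directions of its elements are dense. Choose $D\in D_0+\Lambda$ whose projection has direction close to one orthogonal to $\Pi$. There is then a {\it rational} plane in $\Lambda\otimes\R$ which is close to $\Pi$ and orthogonal to $D$.

The corresponding surface $S$ has Picard number $20$ and $D\in\Pic S$. Since $D$ has degree one on the generic fibre, Riemann-Roch gives a section.
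\end{prf}

Fix a section $O$ as origin, and write
$$\Pic S=\Z O\oplus\Z F\oplus\Gamma,$$
where $\Gamma$, of rank $18$, is orthogonal to $O$ and $F$. On $\Gamma$ we use the positive definite form $\langle P,Q\rangle=-P\cdot Q$, and put $q(P)=\frac12\langle P,P\rangle\in\Z$. Since the fibres are irreducible, $\Gamma$ is isomorphic to the group of sections \cite{Sh}. The section corresponding to $P$ is a smooth rational curve of class
\begin{equation}\label{sec}
s_P=O+P+q(P)F.
\end{equation}

The discriminant group of $\Gamma$ is isomorphic to that of the transcendental lattice, so it has at most two generators. The Smith normal form of the Gram matrix of $\Gamma$ therefore contains an entry $1$. We can thus fix $U\in\Gamma$ such that the equation
\begin{equation}\label{unit}
\langle U,W\rangle=1
\end{equation}
has a solution $W\in\Gamma$, and hence arbitrarily large solutions.

\subsection{Zeros of sections}

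A {\it simple zero} of $P\in\Gamma$ is a point $t\in\CP^1$ with smooth fibre, over which $s_P$ meets $O$ transversally. Over a simple zero of $P-Q$ the curves $s_P$ and $s_Q$ meet transversally. The next proof is the familiar argument with Betti coordinates; see \cite{UU} for sharper statements about tangencies.

\begin{prp}\label{zeros}
The number of simple zeros of $P$ tends to infinity as $P\to\infty$ in $\Gamma$.
\end{prp}
\begin{prf}
Let $\Delta\subset\CP^1$ be the set of regular values of $\pi$. Over its universal cover $\tilde\Delta$ the fibres are $\C/(\Z+\tau\Z)$ with $\tau$ holomorphic. Lift a basis of $\Gamma$ to holomorphic functions on $\tilde\Delta$ and extend linearly. For each $P\in\Gamma\otimes\R$ we get a holomorphic function $f_P=\beta_1+\tau\beta_2$, where $\beta_P=(\beta_1,\beta_2)$ is a smooth map $\tilde\Delta\to\R^2$. For $P\in\Gamma$, the simple zeros correspond to the regular points of $\beta_P$ with value in $\Z^2$. Since
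$$d\beta_1+\tau\,d\beta_2=df_P-\beta_2\,d\tau$$
is of type $(1,0)$, the rank of $d\beta_P$ at any point is $0$ or $2$.

We claim that $\beta_P$ is non-constant for all non-zero $P\in\Gamma\otimes\R$. The failure of $\beta_P$ to be equivariant for the monodromy is a cocycle, and this defines a homomorphism
$$\Gamma\to H^1(\pi_1(\Delta),\Z^2).$$
If $P$ is in its kernel, we can add an integer vector to $\beta_P$ to make it equivariant. Scaling then gives a homotopy of sections from $s_P$ to $O$ over $\Delta$. So $s_P-O$ vanishes in $H^2(\pi^{-1}(\Delta))$, and is a combination of components of fibres. These all have class $F$, so $P=0$. The homomorphism is therefore injective, and remains so after tensoring with $\R$. If $\beta_P$ is constant its cocycle is a real coboundary, and the claim follows.

Now let $P_n\to\infty$ in $\Gamma$. Passing to a subsequence, assume that $P_n/|P_n|\to P$. By the claim $\beta_P$ has a regular point. Take a small closed disc around it which embeds in $\Delta$ and on which $\beta_P$ is an embedding. On this disc $\beta_{P_n}/|P_n|$ converges to $\beta_P$ in $C^1$. For large $n$ it is therefore an immersion whose image contains a fixed open set. So the number of simple zeros of $P_n$ is at least a positive multiple of $|P_n|^2$.
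\end{prf}

\subsection{Blowing up sections}

Take $T\in\Gamma$. The line bundle $H=3O+T$ has degree $3$ on each fibre and embeds it as a plane cubic. Thus $S$ is a divisor in a $\CP^2$-bundle $Z\to\CP^1$. The class $K_Z+S$ is pulled back from the base and is trivial on $S$, so $S$ is anticanonical.

The normal bundle $N_Z$ of $S$ in $Z$ is $3H$ plus a multiple of $F$. Its square is $-K_Z^3$, which equals $54$ for every $\CP^2$-bundle over $\CP^1$. Since $H^2=-18-2q(T)$, this gives
\begin{equation}\label{normal}
N_Z=9O+3T+(12+q(T))F.
\end{equation}

Let $P_1,\dots,P_m$ be a sequence in $\Gamma$, with repetitions allowed, and put $C_k=s_{P_k}$. Blow up $Z$ along $C_1$. The proper transform of $S$ is isomorphic to $S$ and is again anticanonical. Blow up the curve $C_2$ in this copy of $S$, and continue in this way. The result is a smooth projective rational threefold $Y\to\CP^1$, containing $S$ as an anticanonical divisor with normal bundle $N_Z-\sum C_k$.

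A basis for $H^2(Y)$ consists of the relative hyperplane class $h$, the fibre class $f$ and the total transforms $E_k$ of the exceptional divisors. These restrict on $S$ to $H$, $F$ and $C_k$. In the basis of $H_2(Y)$ dual to $h,f,-E_1,\dots,-E_m$, let $\ell$ be the element dual to $h$ and $e_k$ the element dual to $-E_k$. Then $S\cdot\ell=3$ and $S\cdot e_k=1$.

\begin{prp}\label{curves}
The threefold $Y\setminus S$ contains a $(-1,-1)$-curve lying over $t\in\CP^1$ in each of the following cases.
\begin{enumerate}
\item The curves $C_i$ and $C_k$, $i<k$, meet transversally over $t$, at a point which lies on no $C_j$ with $i<j<k$. The class of the curve is then $e_i-e_k$.
\item The point $t$ is a simple zero of $P_i+P_j+P_k-T$, where $i<j<k$, and no two of $C_1,\dots,C_k$ meet over $t$. The class of the curve is then $\ell-e_i-e_j-e_k$.
\end{enumerate}
\end{prp}
\begin{prf}
Suppose that a smooth curve $R$ crosses $S$ transversally at a point of a curve $C\subset S$, and blow up $C$. Near that point the proper transforms of $R$ and $S$ become disjoint. The normal bundle of $R$ is replaced by the subsheaf of sections whose value at the point lies in the direction of $C$, so its degree drops by one. Recall also that a rank two bundle on $\CP^1$ of degree $-2$ with no sections is $\cO(-1)\oplus\cO(-1)$.

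(i) Let $R$ be the fibre of the $i$th blow-up over the given point. Its normal bundle is $\cO\oplus\cO(-1)$, and the sections of this bundle are tangent to the exceptional divisor. The curve crosses $S$ once, and the next centre to meet it is $C_k$. The exceptional divisor cuts $S$ transversally along $C_i$, so $C_k$ is transverse to that divisor. After the $k$th blow-up the normal bundle thus has degree $-2$ and no sections. The curve is now disjoint from $S$, so later blow-ups do not affect it.

(ii) By the group law, the points of $C_i,C_j,C_k$ over $t$ lie on a line $R$ in the plane $Z_t$. This line crosses $S$ transversally at these three points and meets it nowhere else. Its normal bundle in $Z$ is an extension of $\cO$ by $\cO(1)$. After $k$ blow-ups it has degree $-2$, and the curve is disjoint from $S$.

A section of the new normal bundle is a first order deformation of the line which continues to meet $C_i,C_j,C_k$. If it moved $t$, the three sections would be collinear to first order, and the zero of $P_i+P_j+P_k-T$ would not be simple. So it is a section of $\cO(1)$. Since the three curves are transverse to $Z_t$, it vanishes at three points, and is zero.
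\end{prf}

We call curves of the first kind {\it links} and those of the second kind {\it lines}. Curves lying over different points of $\CP^1$ are disjoint.

\section{A threefold with $b_3=4$}

\subsection{The choice of sections}

Take the data of Proposition \ref{pres}, and put
$$m_0=2\sum_{b\in B}n_b,\qquad m=4d+9,\qquad m_1=m-18,$$
where $d$ is so large that $m_1\ge m_0+48$. Fix a surface $S$ as in Proposition \ref{k3} for this $d$. Divide $\{1,\dots,m_0\}$ into intervals $I_b$ of length $2n_b$, one for each $b\in B$, with $I_z=\{m_0-1,m_0\}$.

Call a vector in $\Gamma$ {\it long} if it has at least $m$ simple zeros. By Proposition \ref{zeros}, all but finitely many vectors are long.

\begin{prp}\label{choice}
There are distinct vectors $P_1,\dots,P_{m_0}\in\Gamma$ which, for infinitely many $T\in\Gamma$, can be extended to a sequence $P_1,\dots,P_m$ such that:
\begin{enumerate}
\item $\sum_{k\in I_b}C_k=n_bC$ for a class $C\in\Pic S$ independent of $b$;
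\item $P_{k+1}-P_k$ is long for all $k<m_1$;
\item $C_{m_0-1}$ and $C_{m_1}$ meet transversally at a point which lies on no $C_k$ with $m_0\le k<m_1$;
\item $A,F,C_{m_1+1},\dots,C_m$ is a basis of $\Pic S$;
\item $\sum_{k=1}^mC_k=N_Z+4A$.
\end{enumerate}
\end{prp}
\begin{prf}
We begin with the first $m_0$ terms. The number of vectors with $q(P)\le n$ grows like $n^9$, so $q$ has arbitrarily large level sets. In a large one, say $q=q_0$, choose successively $m_0/2$ pairs $P,-P$, avoiding $0$ and $U$, so that the difference of any two chosen vectors is long. Only a bounded number of vectors is excluded at each step. Put $n_b$ of these pairs in the interval $I_b$. By (\ref{sec}), property (i) holds with $C=2O+2q_0F$.

Next we choose the last $18$ terms. The class $A$ is primitive in $\Pic S/\Z F$, so it extends to a basis $A,D_1,\dots,D_{18}$. After a change of basis among the $D_i$, their degrees on $F$ are $(d',0,\dots,0)$. Here $d'$ is prime to $d$, because there is a section. Replace $D_2$ by $D_2+A$. The degrees are now coprime, and another change of basis makes them all equal to $1$. By (\ref{sec}), a class of degree $1$ is congruent to a section modulo $F$. This gives (iv).

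The remaining terms will be of the form $P_k=V_k+r_kW$. For the terms already chosen put $V_k=P_k$ and $r_k=0$. Put
$$V_{m_1}=P_{m_0-1},\qquad V_{m_0+2}=U,\qquad V_{m_0+4}=V_{m_0+6}=\dots=V_{m_0+46}=0.$$
No two of these positions are adjacent, and none is adjacent to $m_0$. We can therefore choose the other $V_k$, one at a time, so that
\begin{itemize}
\item $V_{k+1}-V_k$ is long and $V_k\ne P_{m_0-1}$, for $m_0\le k<m_1$;
\item $\sum_{k=1}^mV_k=3T_0+4A_0$ for some $T_0\in\Gamma$,
\end{itemize}
where we have written $A=dO+A_0+aF$ with $A_0\in\Gamma$. Each choice has to avoid a finite set, and the last must also lie in a given coset of $3\Gamma$.

Now take a solution $W$ of (\ref{unit}). If it is large enough, then $V_{k+1}-V_k+nW$ is long for all $n\in\Z$ and $m_0\le k<m_1$. By Proposition \ref{zeros} we may also assume that $W$ has a simple zero $t_0$ at which none of the non-zero sections $V_k-P_{m_0-1}$, $m_0\le k<m_1$, vanishes. Put $r_{m_1}=1$. Whatever the other integers $r_k$ may be, (ii) holds. So does (iii), because $P_{m_1}-P_{m_0-1}=W$, and $P_k$ agrees with $V_k$ over $t_0$.

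By (\ref{sec}) and (\ref{normal}), and since $m=4d+9$, property (v) amounts to
\begin{equation}\label{sum}
\sum_kP_k=3T+4A_0,\qquad \sum_kq(P_k)-q(T)=12+4a.
\end{equation}
Put $r_{m_0+2}=j$. At the $22$ positions $m_0+4,m_0+6,\dots,m_0+46$, let $r_k$ take the values
$$-1,\quad -j,\quad \pm j_1,\quad\pm j_2,\quad\pm j_3,\quad\pm j_4,\quad\mbox{and $r$ twelve times.}$$
Let the remaining $r_k$ be zero and put $T=T_0+4rW$. Then $\sum r_k=12r$, and the first equation in (\ref{sum}) holds. Using (\ref{unit}), the second becomes
$$j-4r\langle T_0,W\rangle+2q(W)\,(j^2+j_1^2+j_2^2+j_3^2+j_4^2-2r^2)=a',$$
where the integer $a'$ is independent of $r,j,j_1,\dots,j_4$.

Given $r$, choose $0\le j<2q(W)$ so that this holds modulo $2q(W)$. The equation then prescribes an integer value $2r^2+O(r)$ for $j_1^2+\dots+j_4^2$. For all large $r$ this value is positive, and Lagrange's four square theorem gives a solution.
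\end{prf}

\subsection{Smoothing}

For any $T$ as in Proposition \ref{choice}, form the threefold $Y$ and glue it to $\CP^3$ along the quartic:
$$X_0=Y\cup_S\CP^3.$$
We use the theorem of Kawamata and Namikawa (\cite{KN}, Theorem 4.2), in the form without projectivity given in \cite{HS}, Section 2. It states that {\it a proper simple normal crossing threefold $X_0$ is the central fibre of a family over a disc, with smooth total space and smooth general fibre, provided that it is $d$-semistable, its dualizing sheaf is trivial, $H^2(X_0,\cO)=0$, and $H^1(\cO)=0$ on each component.}

For two components, $d$-semistability means that the two normal bundles of $S$ are dual, and this is property (v). The dualizing sheaf is trivial because $S$ is connected and anticanonical on both sides. The components are rational, and the sequence
$$0\to\cO_{X_0}\to\cO_Y\oplus\cO_{\CP^3}\to\cO_S\to0$$
gives $H^1(X_0,\cO)=H^2(X_0,\cO)=0$. So the theorem applies. Let $X$ be the fibre over a small $\zeta\ne0$.

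\begin{prp}\label{seed}
The manifold $X$ is a $\partial\bar\partial$-Calabi-Yau threefold with $b_3(X)=4$. The group $H_2(X_0)$ is free with basis $\ell,e_1,\dots,e_{m_1}$, and specialization identifies $H_2(X)$ with the kernel of
$$\deg:H_2(X_0)\to\Z,\qquad \deg\ell=3,\quad\deg e_k=1.$$
\end{prp}
\begin{prf}
Since $H^1(X_0,\cO)=0$, a trivialization of the dualizing sheaf extends to nearby fibres, so $K_X$ is trivial. By semicontinuity $H^1(X,\cO)=H^2(X,\cO)=0$.

As a smooth manifold, $X$ is obtained by removing tubular neighbourhoods of $S$ from $Y$ and $\CP^3$ and identifying the boundary circle bundles. The specialization map $X\to X_0$ collapses the circles \cite{Cl}. By van Kampen's theorem $\pi_1(X)$ is normally generated by one such circle. This circle bounds a disc, since a fibre of the last blow-up crosses $S$ exactly once. So $X$ is simply connected.

By Mayer-Vietoris, $H_2(X_0)$ is the cokernel of $H_2(S)\to H_2(Y)\oplus H_2(\CP^3)$. The dual map has image in the primitive sublattice $\Pic S\subset H^2(S)$. By (iv) it takes the twenty basis elements consisting of $f,E_{m_1+1},\dots,E_m$ and the hyperplane class of $\CP^3$ to a basis of $\Pic S$. So the cokernel is freely generated by the elements dual to the rest of the basis, which are $\ell,e_1,\dots,e_{m_1}$.

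The relative homology of the collapsing map is $H_k(X_0,X)\cong H_{k-2}(S)$, by the Thom isomorphism. As $H_1(S)=0$, we get an exact sequence
$$0\to H_2(X)\to H_2(X_0)\to\Z\to0.$$
Intersection with the divisor $\CP^3$ in the total space is the homomorphism $\deg$. It is surjective and vanishes on $H_2(X)$, so its kernel is $H_2(X)$. In particular $b_2(X)=m-18$. The Euler characteristic is
$$\chi(X)=\chi(Y)+\chi(\CP^3)-2\chi(S)=(6+2m)+4-48,$$
and this gives $b_3(X)=4$.

It remains to prove the $\partial\bar\partial$-lemma. General criteria are given in \cite{Ch} and \cite{Lee}, but our case can be checked directly. The components of $X_0$ are K\"ahler, so Steenbrink's theory applies (\cite{PS}, Section 11.2). The Hodge-de Rham spectral sequence of $X$ degenerates, and the Hodge bundles extend over $\zeta=0$ to give the Hodge filtration of a limiting mixed Hodge structure. In degree two this structure is a quotient of $H^2(X_0)$, which has type $(1,1)$. Hence $H^0(X,\Omega^2)=0$, and $H^0(X,\Omega^1)=0$ since $b_1=0$. By \cite{DGMS}, 5.21 (see \cite{Fr19}, Corollary 1.6), we need only show that
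\begin{equation}\label{opp}
H^3(X,\C)={\cal F}^2\oplus\overline{{\cal F}^2},
\end{equation}
where ${\cal F}^\bullet$ is the Hodge filtration.

Both components have $H^3=0$. So the limiting structure in degree three has just two graded pieces,
$${\rm Gr}_4=(\Pic S)^\perp(-1),\qquad {\rm Gr}_2=H^2(S)/\Pic S,$$
of types $(3,1)+(1,3)$ and $(2,0)+(0,2)$. The logarithm $N$ of the monodromy satisfies $N^2=0$. Up to a non-zero factor it induces the natural map from the first piece to the second, which is a rational isomorphism. Thus if $\alpha$ spans the limiting ${\cal F}^3$, then $\alpha,N\alpha$ span the limiting ${\cal F}^2$, and $\alpha,N\alpha,\bar\alpha,N\bar\alpha$ is a basis of $H^3$.

Put $\eta=(\log\zeta)/2\pi i$, with bounded real part. In a flat trivialization, and for the appropriate sign of $N$, the space ${\cal F}^2$ of $X$ is spanned by vectors
$$\alpha+\eta N\alpha+O(|\zeta\eta|),\qquad N\alpha+O(|\zeta\eta|).$$
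Their exterior product tends to $\alpha\wedge N\alpha$ as $\zeta\to0$. This proves (\ref{opp}) for small $\zeta$.
\end{prf}

\subsection{The cubic form}

Put $x_k=x_b$ for $k\in I_b$, and $x_k=0$ for $k>m_0$. Define
$$x:H_2(X_0)\to L,\qquad x(\ell)=0,\quad x(e_k)=x_k\quad(k\le m_1).$$
We use the same letter for the restriction to $H_2(X)$. This restriction is surjective, since $x(e_k-e_{m_0})=x_k$ and $\Sigma$ generates $L$.

The threefold $X$ depends on $T$. The essential point is that the part of its cubic form and Pontryagin class which we are going to keep does not.

\begin{prp}\label{const}
The element $x_*w(X)\in\cW(L)$ is independent of $T$.
\end{prp}
\begin{prf}
Take $\xi\in L^*$ and put $\xi_k=\xi(x_k)$. By Proposition \ref{pres}(iii) and Proposition \ref{choice}(i),
\begin{equation}\label{bal}
\sum_k\xi_kC_k=0,\qquad\sum_k\xi_k^3C_k=0.
\end{equation}
So the class $D=-\sum\xi_kE_k$ on $Y$ restricts to zero on $S$. Extended by zero on $\CP^3$, it gives the class $\xi\circ x$ on $X_0$. This comes from a compactly supported class on $Y\setminus S$, which is diffeomorphic to an open subset of $X$. The cube of $\xi\circ x$ on $X$ and its product with $p_1(X)$ are therefore $D^3$ and $p_1(Y)\cdot D$.

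We compute these numbers one blow-up at a time by (\ref{blow}), starting from the zero class on $Z$. At the $k$th step the coefficient is $\xi_k$. The degree of the previous class on the centre, and the degree of the normal bundle of the centre, are
$$-\sum_{i<k}\xi_i\,C_i\cdot C_k\qquad\mbox{and}\qquad -2+\Big(N_Z-\sum_{i<k}C_i\Big)\cdot C_k.$$
For $k>m_0$ both $\xi_k$ and the first of these vanish, so the step contributes nothing. For $k\le m_0$ the curves involved are fixed, and $T$ enters only through $N_Z$. The terms containing $N_Z$ add up to $N_Z\cdot\sum\xi_k^3C_k$ in $D^3$, and to $N_Z\cdot\sum\xi_kC_k$ in $p_1\cdot D$. Both vanish by (\ref{bal}).
\end{prf}

\section{Existence}

\subsection{Complex structures}

\begin{thm}\label{main}
Let $M$ be a closed, oriented, simply connected spin $6$-manifold with $b_3(M)\ge6$. Then $M$ has a complex structure, compatible with its orientation, whose canonical bundle is holomorphically trivial and which satisfies the $\partial\bar\partial$-lemma.
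\end{thm}
\begin{prf}
We continue with the notation above. We first list the curves that we need in $Y\setminus S$.

{\it Links.} Take a link of class $e_k-e_{k+1}$ whenever $k$ and $k+1$ lie in the same interval $I_b$ with $b\ne z$, and whenever $m_0\le k<m_1$. Take also a link of class $e_{m_0-1}-e_{m_1}$. Regard these as the edges of a graph on $\{1,\dots,m_1\}$. The graph is a disjoint union of paths, one for each $b\in B$. The path for $z$ is
$$m_0,\ m_0+1,\ \dots,\ m_1,\ m_0-1.$$
In every case the path for $b$ has two distinct ends $b',b''$, both in $I_b$.

{\it Lines to be contracted.} For each $b$, assign the end $b'$ to one of the triples $\theta_j$ containing $b$, and the end $b''$ to all the others. Each triple then has three distinct indices $k\le m_0$ assigned to it. Take a line of class $\gamma_j=\ell-\sum e_k$, where the sum is over these three indices. In addition take $(b_3(M)-6)/2$ further lines of class $\gamma_1$.

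{\it Lines to be flopped.} By Propositions \ref{gen} and \ref{const} there are integers $a_\sigma\ge0$, independent of $T$, with
\begin{equation}\label{error}
w(M')-x_*w(X)=\sum_{\sigma\in\Sigma}a_\sigma\,\delta(\sigma).
\end{equation}
For each $\sigma$ choose $k$ with $x_k=\sigma$, and take $a_\sigma$ lines of class $\ell-e_k-e_{m_0-1}-e_{m_0}$. The image of this class under $x$ is $-\sigma$.

\vskip .25cm
For large $T$ all these curves exist and can be chosen over distinct points of $\CP^1$. The link $e_{m_0-1}-e_{m_1}$ is given by Propositions \ref{choice}(iii) and \ref{curves}(i). There are fewer than $m$ links in all, and by Proposition \ref{choice}(ii) each of the others can be placed over any one of at least $m$ points.

As for the lines, the number required is independent of $T$. So are the sections $C_1,\dots,C_{m_0}$, and the finite set of points over which two of them meet. For $i<j<k\le m_0$, the number of simple zeros of $P_i+P_j+P_k-T$ tends to infinity with $T$, by Proposition \ref{zeros}. Proposition \ref{curves}(ii) therefore supplies all the lines.

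Fix such a $T$. The curves are disjoint and lie in the smooth part of $X_0$, and their normal bundles have no cohomology. By Kodaira's stability theorem \cite{Ko} they deform to disjoint $(-1,-1)$-curves in $X$, in the same homology classes, when $\zeta$ is small.

Flop the curves of the third group. We obtain a $\partial\bar\partial$-Calabi-Yau threefold $X^+$ with $H_2(X^+)=H_2(X)$. The Euler characteristic is unchanged, so $b_3(X^+)=4$. By (\ref{flop}) and (\ref{error}),
\begin{equation}\label{right}
x_*w(X^+)=w(M').
\end{equation}

Let $c=(c_1,\dots,c_n)$ be the classes of the curves of the first two groups, which are unaffected by the flops. The classes of the links are linearly independent. The quotient of $H_2(X_0)$ by them is $\Lambda_B$, and $\gamma_j$ maps to $y(\theta_j)$. By Proposition \ref{pres}(i), the $c_i$ thus generate the kernel of $(\rho x,\deg):H_2(X_0)\to G\oplus\Z$, which is
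$$K=\ker\big(\rho x:H_2(X^+)\to G\big).$$
By Proposition \ref{pres}(ii),
\begin{equation}\label{count}
n-\rk K=1+\tfrac12(b_3(M)-6)=\tfrac12(b_3(M)-4).
\end{equation}

Consider now $\sum\epsilon_j\gamma_j$. It maps to zero in $\Lambda_B$, and each $e_{b'}$ occurs in exactly one $\gamma_j$. Hence
$$\sum_j\epsilon_j\gamma_j=\sum_{b\in B}\pm(e_{b'}-e_{b''}).$$
Each $e_{b'}-e_{b''}$ is a signed sum of all the links in the path for $b$. Sharing the coefficient $\epsilon_1$ equally among the lines taken for $\gamma_1$, we obtain a rational relation among the $c_i$ in which no coefficient is zero. By Theorem \ref{coni}, the manifold $X^+/c$ has the structure of a $\partial\bar\partial$-Calabi-Yau threefold.

It remains to identify this manifold. Let $c'$ be a basis for the kernel of the surjection $x:H_2(X^+)\to L$, and let $\tilde g$ be a lift of $g=(g_1,\dots,g_s)$ to $H_2(X^+)$. Together these form a basis of $K$. By Proposition \ref{surg}(iii),
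$$X^+/c\;\cong\;X'/g,\qquad\mbox{where}\quad X'=X^+/(c',0,\dots,0)$$
and the number of zeros is given by (\ref{count}). By Proposition \ref{surg} and (\ref{right}),
$$H_2(X')=L,\qquad w(X')=w(M'),\qquad b_3(X')=b_3(M)=b_3(M').$$
Wall's theorem gives a diffeomorphism from $X'$ to $M'$ inducing the identity on $L$. Hence $X^+/c\cong M'/g\cong M$.
\end{prf}

\begin{ex}
If $M_0$ is any closed simply connected spin $6$-manifold, the theorem applies to $M_0\#3(S^3\times S^3)$. We may take for $M_0$ any homotopy $\CP^3$, any connected sum of copies of $S^2\times S^4$, or any simply connected spin rational homology sphere. So with $b_3=6$, that is with $h^{2,1}=2$, every finitely generated abelian group occurs as $H_2$ of a $\partial\bar\partial$-Calabi-Yau threefold. So does every cubic form and Pontryagin class allowed by Wall's congruence.
\end{ex}

\subsection{Critical points}

We return to the functional $\Phi$.

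\begin{thm}\label{hodge}
Let $M$ be a closed, oriented, simply connected $6$-manifold with $b_3(M)\ne2,4$, and let $a\in H^3(M,\R)$. The restriction of $\Phi$ to the class $a$ has a critical point with $\lambda(\Omega)<0$ everywhere if and only if $M$ is spin and $a\ne0$. In that case the critical point can be chosen so that the Hessian is nondegenerate transverse to the action of $\Diff(M)$.
\end{thm}
\begin{prf}
By \cite{Hi}, Section 5.1, such critical points are the real parts of nowhere vanishing holomorphic $3$-forms $\Omega+i\hat\Omega$. If one exists then $c_1=0$, so $M$ is spin. Moreover $\Omega$ and $\hat\Omega$ are closed and $\Omega\wedge\hat\Omega$ is a volume form, so $a\ne0$.

Conversely, suppose that $M$ is spin and $a\ne0$, so that $b_3\ge6$. Consider the complex structures on the oriented manifold $M$ which satisfy the $\partial\bar\partial$-lemma. Let ${\cal U}\subset H^3(M,\R)$ be the set of classes of real parts of their holomorphic volume forms. By \cite{Hi}, Section 5.2, the corresponding critical points are nondegenerate, so we must show that $a\in{\cal U}$.

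The set ${\cal U}$ is non-empty by Theorem \ref{main}. It is open, by the description of the local moduli space in \cite{Hi}, Section 6, and because the $\partial\bar\partial$-lemma is stable under small deformations. It is invariant under non-zero scalars and under diffeomorphisms.

Now $M$ is the connected sum of a manifold with $b_3=0$ and copies of $S^3\times S^3$ (\cite{Wall}, Theorem 1). Every automorphism of the intersection form of a connected sum of copies of $S^3\times S^3$ is induced by a diffeomorphism \cite{Kr}, which we may take to fix a disc. So ${\cal U}$ is invariant under the full integral symplectic group of the intersection form $\omega$ on $H^3(M,\R)$.

Since ${\cal U}$ is an open cone, it contains an integral class $u$ with $\omega(a,u)\ne0$. The transvections along $u$ take $a$ to
$$a_n=a+n\,\omega(a,u)\,u,\qquad n\in\Z.$$
As $n\to\infty$ the class $a_n/n$ tends to $\omega(a,u)u\in{\cal U}$. So $a_n\in{\cal U}$ for large $n$, and therefore $a\in{\cal U}$.
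\end{prf}

\begin{rmk}
The bound $b_3\ge6$ is the limit of this construction. The transcendental lattice of a K3 surface has rank at least two, so the first smoothing contributes at least $4$ to $b_3$, and the relation in Theorem \ref{coni} contributes $2$ more. Some manifolds with $b_3=2$ or $4$ do carry critical points, for example rigid projective Calabi-Yau threefolds and the connected sum of two copies of $S^3\times S^3$. We do not know whether all simply connected spin manifolds with these Betti numbers do.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Ch} K.-W. Chen, {\it On the Hodge structures of global smoothings of normal crossing varieties}, arXiv:2404.19229.

\bibitem{Cl} C. H. Clemens, {\it Degeneration of K\"ahler manifolds}, Duke Math. J. {\bf 44} (1977), 215--290.

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, {\it Real homotopy theory of K\"ahler manifolds}, Invent. Math. {\bf 29} (1975), 245--274.

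\bibitem{En} P. Engel, {\it Complex structures on $S^6$}, arXiv:2609.38442.

\bibitem{FP} J. Fine and D. Panov, {\it Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. {\bf 14} (2010), 1723--1763.

\bibitem{Fr86} R. Friedman, {\it Simultaneous resolution of threefold double points}, Math. Ann. {\bf 274} (1986), 671--689.

\bibitem{Fr91} R. Friedman, {\it On threefolds with trivial canonical bundle}, Proc. Sympos. Pure Math. {\bf 53} (1991), 103--134.

\bibitem{Fr19} R. Friedman, {\it The $\partial\bar\partial$-lemma for general Clemens manifolds}, Pure Appl. Math. Q. {\bf 15} (2019), 1001--1028; arXiv:1708.00828.

\bibitem{GFL} S. Guo, E. X. Fang and J. Lu, {\it A complex structure on $S^2\times S^4$}, arXiv:2609.05504.

\bibitem{HS} K. Hashimoto and T. Sano, {\it Examples of non-K\"ahler Calabi-Yau $3$-folds with arbitrarily large $b_2$}, Geom. Topol. {\bf 27} (2023), 131--152; arXiv:1902.01027.

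\bibitem{Hi} N. Hitchin, {\it The geometry of three-forms in six and seven dimensions}, arXiv:math/0010054.

\bibitem{Huy} D. Huybrechts, {\it Lectures on K3 surfaces}, Cambridge University Press (2016).

\bibitem{KN} Y. Kawamata and Y. Namikawa, {\it Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi-Yau varieties}, Invent. Math. {\bf 118} (1994), 395--409.

\bibitem{Ko} K. Kodaira, {\it On stability of compact submanifolds of complex manifolds}, Amer. J. Math. {\bf 85} (1963), 79--94.

\bibitem{Kr} M. Kreck, {\it Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Lecture Notes in Math. {\bf 763}, Springer (1979), 643--663.

\bibitem{Lee} T.-J. Lee, {\it Finite distance problem on the moduli of non-K\"ahler Calabi-Yau $\partial\bar\partial$-threefolds}, arXiv:2404.19125.

\bibitem{LT} P. Lu and G. Tian, {\it The complex structures on connected sums of $S^3\times S^3$}, in ``Manifolds and geometry (Pisa, 1993)'', Cambridge University Press (1996), 284--293.

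\bibitem{OV} Ch. Okonek and A. Van de Ven, {\it Cubic forms and complex $3$-folds}, Enseign. Math. {\bf 41} (1995), 297--333.

\bibitem{PS} C. Peters and J. Steenbrink, {\it Mixed Hodge structures}, Springer (2008).

\bibitem{RYY} S. Rao, S. Yang and X. Yang, {\it Dolbeault cohomologies of blowing up complex manifolds}, J. Math. Pures Appl. {\bf 130} (2019), 68--92.

\bibitem{SD} B. Saint-Donat, {\it Projective models of K3 surfaces}, Amer. J. Math. {\bf 96} (1974), 602--639.

\bibitem{Sh} T. Shioda, {\it On the Mordell-Weil lattices}, Comment. Math. Univ. St. Pauli {\bf 39} (1990), 211--240.

\bibitem{Ti} G. Tian, {\it Smoothing $3$-folds with trivial canonical bundle and ordinary double points}, in ``Essays on mirror manifolds'', International Press (1992), 458--479.

\bibitem{UU} D. Ulmer and G. Urz\'ua, {\it Transversality of sections on elliptic surfaces with applications to elliptic divisibility sequences and geometric surfaces}, Selecta Math. {\bf 28} (2022).

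\bibitem{Wall} C. T. C. Wall, {\it Classification problems in differential topology V. On certain $6$-manifolds}, Invent. Math. {\bf 1} (1966), 355--374.

\bibitem{Yau} S.-T. Yau, {\it Open problems in geometry}, Proc. Sympos. Pure Math. {\bf 54}, Part 1 (1993), 1--28, Problem 52.

\bibitem{Zh} A. V. Zhubr, {\it Closed simply connected six-dimensional manifolds: proofs of classification theorems}, St. Petersburg Math. J. {\bf 12} (2001), 605--680.

\end{thebibliography}
\end{document}
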